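# The spectral curve of a parametric Bäcklund transformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a hyperbolic equation in the plane have no Darboux invariants. Suppose it admits a rank-one Bäcklund transformation that depends on a non-removable parameter and does not reduce to linear ODEs. With no ansatz and no symmetry assumption, we prove that the transformation is of Riccati type and that the parameter lives on a compact algebraic curve. The resulting Lax pair has exactly two poles, both simple with nilpotent residue. For Monge–Ampère equations the genus is 0, 1 or 2, and all three values occur. In genus 2 we classify the equations and the transformations. We also prove that the parameter forces infinitely many conservation laws, and that the curve is a Bäcklund invariant.

## 1. Introduction

### 1.1 Previous results

Bäcklund's problem asks which equations have Bäcklund transformations. Clelland [C] classified the homogeneous transformations between hyperbolic Monge–Ampère systems. She noted that this omits the inhomogeneous ones and ignores the parameter on which soliton theory depends.

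Clelland and Ivey [CI1] introduced invariants of parametric transformations. They set the goal of relating such transformations to other signs of integrability, such as infinite hierarchies of conservation laws. Transformations of Darboux integrable equations are treated in [CI2, AF]. Quasilinear autonomous transformations between equations $u_{xy}=F$ form, apart from a Monge-integrable family, a finite-dimensional set [CI3]. Hu proved that generic rank-one transformations depend on at most six functions of three variables [H1]. He also found examples of cohomogeneity at most three, and obstructions for special classes [H1, H2].

Baran and Marvan [BM] gave a computer-assisted classification of Weingarten surfaces with parametric $\mathfrak{sl}_2$ Lax pairs of restricted order. For evolution equations, Igonin and Manno [IM] obtain obstructions to Bäcklund transformations from Lie algebras that involve algebraic curves in examples.

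Vector bundles on curves are known to *produce* Lax pairs [K], and Hecke correspondences to produce Bäcklund transformations [LOZ]. Our main theorem is a converse: it constructs the curve and the bundle from an arbitrary local parametric transformation.

### 1.2 Definitions

Everything is local and holomorphic. Real-analytic equations are covered by complexification.

A **hyperbolic system** is a manifold $M$ with rank-two distributions $V_\pm$ such that
$$V_+\cap V_-=0,\qquad [V_+,V_-]\subset V:=V_+\oplus V_-.$$
Its solutions are surfaces with coordinates $x,y$ such that $\partial_x\in V_+$ and $\partial_y\in V_-$. Hyperbolic Monge–Ampère systems are the case where $\dim M=5$ and $V$ is contact. Every scalar second-order hyperbolic equation in the plane gives a hyperbolic system with $\dim M=7$ [BGH].

The bundle $\mathbb P(V_+)$ is again a hyperbolic system. Its $V_+$ consists of the vectors projecting into the tautological line. Its $V_-$ is lifted by the partial connection $[v_-,v_+]\bmod V_-$. Iterating $n$ times gives $M^n_+$, of dimension $\dim M+n$, in which the $n$-jets of immersed unparametrized $V_+$-curves form an open set. Define $M^n_-$ likewise. A *prolongation* is the result of finitely many such steps of either sign.

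A **Darboux invariant** is a nonconstant local first integral of $V_\mp$ on some $M^n_\pm$, $n\ge0$. If there is none, each of $V_\pm$ is bracket generating at generic points.

An **extension** of $M$ is a linear lift $v\mapsto\hat v=v+A_v$ of $V$ to $M\times\{w\}$, with $A_v$ a multiple of $\partial_w$, such that
$$[\hat v_+,\hat v_-]=\widehat{[v_+,v_-]}\qquad(v_\pm\in V_\pm).\tag{1}$$
Thus $w$ satisfies a compatible pair of ODEs along each solution. A rank-one Bäcklund transformation is a six-manifold with projections to two Monge–Ampère systems. Each projection, or *leg*, is an extension.

Let $A$ depend on parameters $\lambda$. The family is **essential** if on no open set can a change of coordinate $\tilde w(m,w,\lambda)$ make $A$ affine in $\tilde w$ or independent of $\lambda$.

Let $\Sigma$ be a compact Riemann surface of genus $g$, and let $\Pi\subset\Sigma$ be finite. A **$\Pi$-marked bundle** is a $\mathbb P^1$-bundle $P\to\Sigma$ with a point $\ell_p\in P_p$ for each $p\in\Pi$.

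Let $p_+\neq p_-$, and let $\mathcal P\to M\times\Sigma$ be a family of $\{p_+,p_-\}$-marked bundles, with marks $\ell_\pm$. A **Hecke connection** is a meromorphic lift of $V$ to $\mathcal P$ that is tangent to the fibres of $\mathcal P\to\Sigma$, satisfies (1), and has these properties for $v\in V_\pm$:

* $\hat v$ is holomorphic except over $p_\pm$, and is tangent to $\ell_\mp$;
* over $p_\pm$ it has at most a simple pole, whose residue vanishes to second order at $\ell_\pm$.

Restriction to any $z\neq p_\pm$ gives an extension of Riccati type.

### 1.3 Results

**Theorem A.** *Let $M$ be a hyperbolic system without Darboux invariants, with an essential family of extensions. Near a generic point there are a marked curve $(\Sigma,p_+,p_-)$, a family $\mathcal P$ with a Hecke connection, and a nonconstant map $\lambda\mapsto z(\lambda)\in\Sigma$, such that the given extensions are locally the restrictions to $z=z(\lambda)$. The Kodaira–Spencer map of the family of marked bundles is surjective, and*
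$$3g-1\le\dim M.$$

**Corollary.** *If $M$ is Monge–Ampère, one of the following holds near a generic point.*

* *$g=0$. Along solutions the family has the form*
$$w_x=za+bw+cw^2,\qquad w_y=z^{-1}\alpha w^2+\beta w+\gamma .$$
*On generic solutions one can choose $x,y$ with $ac=\alpha\gamma=1$. Then $\varphi=\log(a\alpha)$ satisfies $\varphi_{xy}=-4\sinh\varphi$.*
* *$g=1$. The family is pulled back from the elliptic Lax pair (cf. [Ch]) of*
$$S_y=S\times JT,\qquad T_x=JS\times T,\qquad S\cdot S=T\cdot T=0,$$
*where $S,T\in\mathbb C^3$ and $J$ is constant and diagonal.*
* *$g=2$. Then $M$ is locally isomorphic to the system $\mathcal H_{\{p_+,p_-\}}$ of Theorem C.*

A *conservation law* is a section $\omega$ of $V^*$ on a prolongation with $d\omega(V_+,V_-)=0$. It is *trivial* if $\omega=dF|_V$ on some prolongation.

**Theorem B.** *Under the hypotheses of Theorem A, $M$ has infinitely many conservation laws that are linearly independent modulo trivial ones.*

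The *elementary transformation* at $\ell_p$ blows up $\ell_p$, contracts the old fibre, and marks the resulting point.

**Theorem C.** *Let $p_\pm\in\Pi$ and $d=3g-3+|\Pi|\ge5$. Near a generic point, the $d$-dimensional moduli space $\mathcal H_\Pi$ of marked bundles is a hyperbolic system without Darboux invariants. It carries a Hecke connection whose restrictions form an essential family.*

*If $(g,|\Pi|)$ is $(0,8)$, $(1,5)$ or $(2,2)$, then $\mathcal H_\Pi$ is Monge–Ampère. For each $z\notin\Pi$, the Hecke correspondence*
$$\mathcal H_\Pi\xleftarrow{\ \pi_1\ }\mathcal H_{\Pi\cup\{z\}}\xrightarrow{\ \pi_2\ }\mathcal H_\Pi$$
*is then a Bäcklund transformation that is generic in the sense of [H1]. Here $\pi_1$ forgets the mark over $z$, and $\pi_2$ does so after the elementary transformation at that mark.*

**Theorem D.** *(a) Let $M_1,M_2$ satisfy the hypotheses of Theorem A. Let $N$ be a hyperbolic system of any dimension on which each of $V_\pm$ is bracket generating. Suppose there are submersions $N\to M_i$ taking $V_\pm$ isomorphically to $V_\pm$. Then the two marked curves are isomorphic, and the pulled-back Hecke connections differ by a gauge transformation meromorphic on $\Sigma$.*

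*(b) The system $\mathcal H_\Pi$ determines $(\Sigma,p_+,p_-,\Pi)$. Two such systems are related by some $N$ as in (a) if and only if their triples $(\Sigma,p_+,p_-)$ are isomorphic.*

*(c) Consider a parametric rank-one Bäcklund transformation between Monge–Ampère systems without Darboux invariants. If both legs are essential and one has genus 2, then for generic $\lambda$ it is locally the Hecke correspondence.*

Each of the three genera therefore gives a five-parameter family of inequivalent integrable Monge–Ampère equations.

**Scope.** Some hypothesis on invariants is necessary: for $u_{xy}=0$, the system $w_x=F(u_x,w,\lambda)$, $w_y=0$ is an extension for every $F$. An equation $u_{xy}=F$ always has the invariants $x$ and $y$. If the equation and the family are autonomous, as for sine-Gordon, one first divides by translations. This gives a hyperbolic system with coordinates $u,u_x,u_y,u_{xx},u_{yy}$, to which the theorems apply when it has no invariants.

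In genus 0 and 1 the Corollary classifies equations up to differential substitution, not up to contact equivalence. We do not classify real forms, or transformations without an essential parameter.

**Methods.** The proof is modelled on arithmeticity theorems for lattices in products, such as [BMZ]. It uses holonomy algebras as in [WE], Razmyslov's idea of recovering a ring from Wronskians [R], a growth count inspired by Willis's scale function [W], and the Drinfeld–Sokolov normal form [DS].

We use the following standard facts. Let $\mathfrak a\subset\operatorname{ad}P$ be the sheaf of vertical vector fields vanishing at the marks, so $\chi(\mathfrak a)=3-3g-|\Pi|$. Marked bundles form a smooth stack with tangent space $H^1(\mathfrak a)$. It has two irreducible components, which we identify by the elementary transformation at $\ell_+$. Generically $H^0(\mathfrak a)=0$ when $3g-3+|\Pi|\ge5$.

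## 2. Holonomy algebras

In §§2–5 we assume the hypotheses of Theorem A. Every statement has a mirror image with $+$ and $-$ exchanged.

Fix a point $m_0$ where both $V_\pm$ are bracket generating, and coordinates $m_1,\dots,m_d$ centred there. We work with germs, and write $\mathcal O=\mathcal O_{M,m_0}$.

Let $\mathcal A^n_\pm$ be the $\mathcal O$-module spanned by brackets of length at most $n$ of lifts of sections of $V_\pm$. It is finitely generated. Equation (1) and the Jacobi identity give, by induction,
$$[\mathcal A^n_+,\mathcal A^l_-]\subset\mathcal A^n_++\mathcal A^l_-.\tag{2}$$
Put $\mathcal A_\pm=\bigcup_n\mathcal A_\pm^n$. Then $\mathcal A=\mathcal A_++\mathcal A_-$ is a Lie algebra. Choose $n_0$ and $X_i^\pm\in\mathcal A_\pm^{n_0}$ projecting to $\partial_i=\partial/\partial m_i$.

For a submodule $\mathcal B$, let $|\mathcal B|$ be the space of values at $m_0$ of its vertical elements. These values are vector fields $a(w,\lambda)\partial_w$. Define
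$$\Gamma=|\mathcal A|,\quad\Gamma_\pm=|\mathcal A_\pm|,\quad \Gamma^n_\pm=|\mathcal A^n_\pm|,\quad\Gamma^{n,l}=|\mathcal A^n_++\mathcal A^l_-|,\quad U_\pm=|\mathcal A^1_\pm+\mathcal A_\mp|.$$
Both $\Gamma$ and $\Gamma_\pm$ are complex Lie algebras. Dimensions are over $\mathbb C$ unless stated otherwise.

Transport the coordinate $w$ from $m_0$ along each ray $m=sc$ by the flow of $\sum c_iX^-_i$. We call the result the **minus gauge**. In this gauge $\sum m_iX_i^-$ equals $E=\sum m_i\partial_i$.

**Lemma 1.** *Let $\mathcal A_-\subset\mathcal B\subset\mathcal A$ be a submodule with $[\mathcal A_-,\mathcal B]\subset\mathcal B$. In the minus gauge, the vertical part of each element of $\mathcal B$ has all its Taylor coefficients in $m$ in $|\mathcal B|$.*

*Proof.* If $a\in\mathcal B$ is vertical, its $j$th derivative along the ray $m=sc$ at $m_0$ is the value of $(\operatorname{ad}\sum c_iX_i^-)^ja$. This lies in $|\mathcal B|$, and polarization proves the claim for $a$.

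Write $X_i^-=\partial_i+a_i$. Then
$$(E+1)a_i=[E,X_i^-]+X_i^-\tag{3}$$
is a vertical element of $\mathcal A_-$, so the claim holds for $X_i^-$. These fields and the vertical elements span $\mathcal B$. ∎

Say that an operator $T$ *almost preserves* a subspace $F$ if $\dim(TF+F)/F<\infty$. Such operators form an associative algebra.

**Lemma 2.**

*(a) The spaces $\Gamma^{n,l}$ are finite-dimensional, and $[\Gamma_+^c,\Gamma^{n,l}]\subset\Gamma^{n+c,l}$. For $n,l\ge n_0$,*
$$\Gamma^{n,l}=\Gamma^n_++\Gamma_-^l+\Phi,\qquad\Phi=\operatorname{span}\{(X_i^+-X_i^-)(m_0)\}.$$

*(b) $\dim U_+/\Gamma_-\le2$, $[\Gamma_-,U_+]\subset U_+$, and $U_+$ generates $\Gamma$.*

*(c) The associative algebra generated by $\operatorname{ad}\Gamma$ almost preserves $\Gamma_-$.*

*Proof.* The bracket relations follow from (2). Let $\xi_++\xi_-$ be vertical, with $\xi_+$ projecting to $\sum c_i\partial_i$. Subtracting $\sum c_iX_i^+$ from $\xi_+$ and adding $\sum c_iX_i^-$ to $\xi_-$ gives the decomposition in (a).

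Likewise, in the minus gauge, $U_+=\Gamma_-+\{A_v(m_0):v\in V_+\}$. By Lemma 1 the Taylor coefficients of $A$ lie in $U_+$. Those of all iterated brackets therefore lie in the Lie algebra generated by $U_+$. This proves (b). Since $\operatorname{ad}U_+$ almost preserves $\Gamma_-$, (c) follows. ∎

The next lemma is the only use of the absence of invariants of positive order.

**Lemma 3.** *If $\Gamma$ is infinite-dimensional, so is $\Gamma_-$.*

*Proof.* Suppose $\dim\Gamma_-<\infty$. Then $\dim U_+/\Gamma_-=2$, since otherwise $U_+$ would be a subalgebra and equal $\Gamma$. In the minus gauge, $A$ takes values in $U_+$, maps $V_-$ into $\Gamma_-$, and induces an isomorphism $V_+\to U_+/\Gamma_-$ near $m_0$.

Let $G$ be the simply connected group of $\Gamma_-$; it acts on $U_+$. On the preimage $\tilde V=\tilde V_++\tilde V_-$ of $V$ in $M\times G$, put
$$\omega=\operatorname{Ad}(\gamma^{-1})A+\gamma^{-1}d\gamma.$$
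Its kernel $\mathcal K$ is a rank-two lift of $V_-$. Each $u\in U_+$ determines a field $\xi_u\in\tilde V_+$ with $\omega(\xi_u)=u$. By (1), $d\omega+\frac12[\omega,\omega]$ vanishes on $\tilde V_+\times\tilde V_-$. Hence $[\xi_u,\mathcal K]\subset\mathcal K$.

Take a path $u(x)$ with $u(0)\notin\Gamma_-$. Define $\Psi:M\times G\to M^n_+$ by taking the $n$-jet of the projected trajectory of $\xi_{u(x)}$. The flow preserves $\mathcal K$, so it sweeps any $\mathcal K$-curve into a surface projecting to a solution. Thus $d\Psi$ maps $\mathcal K$ onto $V_-$. At points of the image, all brackets of $V_-$ then lie in the image of $d\Psi$.

Every jet of an immersed $V_+$-curve near $m_0$ arises from some path $u$. So on an open subset of $M_+^n$, the distribution generated by $V_-$ has rank at most $\dim M+\dim G$. For $n>\dim G$ it has a first integral, a contradiction. ∎

**Lemma 4.** *Let $\pi:N\to M$ be a submersion of hyperbolic systems mapping $V_+$ into $V_+$ and $V_-$ isomorphically onto $V_-$. Let $\pi(\mu)=m_0$, and pull back $A$. Consider the combinations of brackets of lifts of $V_-$ whose projection to $N$ vanishes at $\mu$, and let $\Gamma_-(\mu)$ be their space of values at $\mu$.*

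*Then $\Gamma_-(\mu)$ has codimension at most $\nu(\mu)$ in $\Gamma_-$. Here $\nu(\mu)$ is the dimension of the intersection of $\ker d\pi_\mu$ with the distribution generated by $V_-$.*

*Proof.* Use a basis of $V_-$ lifted from $M$. The combinations whose projection to $M$ vanishes at $m_0$ have $\partial_w$-components filling $\Gamma_-$. Their projections to $T_\mu N$ lie in the stated intersection. ∎

## 3. The curve

Let $K$ be the field of meromorphic germs in $(w,\lambda)$, and $K_0$ the subfield of germs independent of $w$. For $a,b,c\in K\partial_w$, let $W(a,b,c)$ be the Wronskian of their coefficients with respect to $w$. It vanishes exactly when $a,b,c$ are dependent over $K_0$. We have
$$\operatorname{ad}_a\operatorname{ad}_{[b,c]}+\operatorname{ad}_b\operatorname{ad}_{[c,a]}+\operatorname{ad}_c\operatorname{ad}_{[a,b]}=-2W(a,b,c).\tag{4}$$
Indeed, with $e=bc'-b'c$,
$$\operatorname{ad}_a\operatorname{ad}_e\,x=ae\,x''-a'e\,x'+(a'e'-ae'')x.$$
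The cyclic sums of $ae$, $a'e$, $a'e'$, $ae''$ are $0$, $0$, $-W$, $W$. In particular, $W$ does not depend on the choice of the coordinate $w$.

For a complex Lie subalgebra $\mathfrak h\subset K\partial_w$, let $R(\mathfrak h)$ be the unital $\mathbb C$-algebra generated by its Wronskians. By (4), $\mathfrak h$ and its ideals are $R(\mathfrak h)$-modules. Commuting (4) with $\operatorname{ad}x$ shows that each derivation $x\in\mathfrak h$ preserves $R(\mathfrak h)$. If $a_i\in\mathfrak h$ and $\delta=W(a_1,a_2,a_3)\ne0$, Cramer's rule gives
$$\textstyle\sum_i R(\mathfrak h)a_i\ \subset\ \mathfrak h\ \subset\ \delta^{-1}\sum_i R(\mathfrak h)a_i.\tag{5}$$

We also recall Lie's normal forms. Commuting fields are proportional over $K_0$. If $[a,b]=a\neq0$, then $\tilde w=b/a$ gives $a=\partial_{\tilde w}$ and $b=\tilde w\partial_{\tilde w}$. So a Lie algebra of dimension at most two over $K_0$ is affine in a suitable coordinate. The same substitution takes an $\mathfrak{sl}_2$-triple to constant multiples of $\partial_{\tilde w}$, $\tilde w\partial_{\tilde w}$, $\tilde w^2\partial_{\tilde w}$.

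Write $R_\pm=R(\Gamma_\pm)$.

**Proposition 5.** *The rings $R_\pm$ have the same fraction field $k\subset K_0$, which is the function field of a compact Riemann surface $\Sigma$. An element of $R_+$ and an element of $R_-$ have no common pole. Moreover,*
$$\mathfrak g:=k\Gamma=k\Gamma_\pm\cong\mathfrak{sl}_2(k).$$

*Proof.* **Step 1: $R_\pm\ne\mathbb C$.** If $W$ vanishes on $\Gamma$, then $\dim_{K_0}K_0\Gamma\le2$, and the family is affine by Lemma 1. Suppose $W$ does not vanish but $R(\Gamma)=\mathbb C$. Then $\Gamma$ is three-dimensional by (5) and perfect by (4). So it is $\mathfrak{sl}_2(\mathbb C)$, and Lie's normal form removes $\lambda$. Both cases are excluded. Hence $R(\Gamma)\neq\mathbb C$ and $\Gamma$ is infinite-dimensional. By Lemma 3, so is $\Gamma_-$.

Suppose $W$ vanishes on $\Gamma_-$. Choose a subspace $\Gamma'\subset\Gamma_-$ of finite codimension for which $I=K_0\Gamma'$ has least $K_0$-dimension. This dimension is one or two. For $x\in\Gamma$, the space $\{y\in\Gamma':[x,y]\in\Gamma'\}$ has finite codimension by Lemma 2(c), so it spans $I$. Thus $I$ is an ideal in $K_0\Gamma$. Either $I$ or $[I,I]$ is a one-dimensional ideal $K_0a$. The centralizer of $a$ is $K_0a$, so $\dim_{K_0}K_0\Gamma\le2$, a contradiction.

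So $W$ does not vanish on $\Gamma_-$, and (5) gives $R_-\ne\mathbb C$.

**Step 2: an algebraic relation.** Let $\rho\in R_+$ and $\tau\in R_-$ be nonzero. By (4) and Lemma 2(a), there is $c$ such that
$$\rho\,\Gamma^{n,l}\subset\Gamma^{n+c,l},\qquad\tau\,\Gamma^{n,l}\subset\Gamma^{n,l+c}$$
for all $n,l$. For large $n,l$, the nonzero finite-dimensional space $F=\Gamma^{n+c,l+c}$ equals $\Gamma^{n+c,l}+\Gamma^{n,l+c}$. Hence $\rho\tau F\subset\rho F+\tau F$. Writing this in a basis of $F$ gives constant matrices $B_1,B_2$ with
$$\det\big(1-\tau^{-1}B_1-\rho^{-1}B_2\big)=0.\tag{6}$$
So $\rho$ and $\tau$ are algebraically dependent. They have no common pole in any function field containing them.

**Step 3: independence of $w$.** Fix nonconstant $\rho\in R_+$ and $\tau\in R_-$. Let $\bar k$ be the algebraic closure of $\mathbb C(\tau)$ in $K$. By (6) it contains $R_+$ and $R_-$.

For $x\in\Gamma_-$ we have $x(\tau)\in R_-$. For $x\in\Gamma_+$ we have $x(\rho)\in R_+$, and therefore $x(\tau)\in\bar k$. The space $\Gamma_++\Gamma_-$ has finite codimension in $\Gamma$. So every $x\in\Gamma$ is carried into it by a nonzero polynomial in $\tau$. Thus $x(\tau)\in\bar k$ for all $x\in\Gamma$.

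If $\partial_w\tau\ne0$, take $\tilde w=\tau$. Every $x=x(\tau)\partial_{\tilde w}$ is then algebraic in $\tilde w$ and independent of $\lambda$. By Lemma 1, $A$ is independent of $\lambda$, which is excluded. Hence $\bar k\subset K_0$.

**Step 4: the Lie algebra.** Let $k=\operatorname{Frac}R_-$. By (4) and (5), $\mathfrak g=k\Gamma_-$ is a perfect three-dimensional Lie algebra over $k$, so it is simple.

For $x\in\Gamma$ and $a\in\Gamma_-$, Lemma 2(c) gives a nonzero $r\in R_-$ with $r[x,a]=[x,ra]\in\Gamma_-$. So $\operatorname{ad}x$ is a derivation of $\mathfrak g$, necessarily inner. The centralizer of $\mathfrak g$ in $K\partial_w$ is zero, so $x\in\mathfrak g$. Thus $R(\Gamma)\subset k$. By symmetry, $k=\operatorname{Frac}R_+$.

**Step 5: finiteness.** Let $e=\dim(\tau\Gamma_++\Gamma_+)/\Gamma_+$, which is finite. Then $\Gamma_+$ has codimension at most $je$ in $\sum_{i\le j}\tau^i\Gamma_+$. Fix $a_1,a_2,a_3\in\Gamma_+$ with Wronskian $\delta\ne0$.

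Suppose $r_0,\dots,r_e\in R_+$ are independent over $\mathbb C(\tau)$. The elements $r=\sum P_i(\tau)r_i$ with $\deg P_i\le j$ form a space of dimension $(e+1)(j+1)$. Letting $j$ grow, we find an infinite-dimensional space of such $r$ with $ra_1\in\Gamma_+$. For these, $r\delta\in R_+$.

In the function field $\mathbb C(\tau,\delta,r_0,\dots,r_e)$, the elements $r\delta$ are regular at the poles of $\tau$, by (6). Elsewhere their poles are bounded by those of the $r_i\delta$. So they lie in a finite-dimensional space, a contradiction.

Therefore $[k:\mathbb C(\tau)]\le e$, and $k$ is a function field. Tsen's theorem gives $\mathfrak g\cong\mathfrak{sl}_2(k)$. ∎

The inclusion $k\subset K_0$ defines the map $z(\lambda)$ near a generic $\lambda$. In a suitable coordinate, $\mathfrak g=k\langle\partial_w,w\partial_w,w^2\partial_w\rangle$.

## 4. The two poles

Let $Q(u)=(u,u)=\frac12\operatorname{tr}(\operatorname{ad}u)^2$ on $\mathfrak g$. Then
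$$[a,[b,c]]=(a,b)c-(a,c)b.\tag{7}$$
For $s\in\Sigma$, let $\mathcal O_s$ be the ring of holomorphic germs, $t$ a local parameter, and $L=\mathfrak{sl}_2(\mathcal O_s[t^{-1}])$. A *lattice* is a free $\mathcal O_s$-submodule of $L$ of rank three. A set is *bounded at $s$* if it lies in a lattice.

Let $S_\pm$ be the set of poles of elements of $R_\pm$. These sets are nonempty and disjoint. By (5), $\Gamma_\pm$ is bounded exactly outside $S_\pm$.

**Lemma 6.** *The set $S_+$ is a single point $p_+$. The largest pole order at $p_+$ of $Q(u)$, $u\in U_+$, is one. The algebra $\Gamma$ is bounded outside $\{p_+,p_-\}$.*

*Proof.* Let $u\in U_+$ be nonzero and put $T=\operatorname{ad}u$. Set
$$N_j=U_++TU_++\dots+T^jU_+.$$
By Lemma 2(b), $T$ maps a subspace of $U_+$ of codimension at most one into $U_+$. This subspace is $\Gamma_-+\mathbb Cu$, or all of $U_+$ if $u\in\Gamma_-$. Therefore
$$\dim N_j/\Gamma_-\le j+2.\tag{8}$$

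Let $e$ be the number of poles of $Q(u)$ outside $S_-$, counted with multiplicity. Since $T$ has rank two over $k$, we can choose $a_1,a_2\in\Gamma_-$ with $Ta_1,Ta_2$ independent over $k$. Choose a finitely generated subalgebra $R'\subset R_-$ with fraction field $k$. It has finite codimension in its normalization, which is the coordinate ring of an affine curve containing $\Sigma\setminus S_-$. Since $T^3=Q(u)T$,
$$N_{2j+1}\supset Q(u)^j\,(R'\,Ta_1+R'\,Ta_2).$$

Map the right side to $\bigoplus_s L/\mathcal O_s\Gamma_-$, where $s$ runs over the poles counted by $e$. By the Chinese remainder theorem, the image has dimension at least $2ej-C$, with $C$ independent of $j$. Comparison with (8) gives $2ej-C\le2j+3$. Hence $e\le1$.

If $Q(u_1)$ and $Q(u_2)$ had poles at different points outside $S_-$, then $Q$ of a generic combination would have both. So there is at most one point outside $S_-$ where $Q|_{U_+}$ has a pole, and that pole is simple.

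At any other $s\notin S_-$, (7) shows that the lattice $\mathcal O_sU_++\mathcal O_s[U_+,U_+]$ is stable under $\operatorname{ad}U_+$. It therefore contains $\Gamma$, and $s\notin S_+$. Since $S_+$ is nonempty, the lemma follows, using also its mirror image. ∎

Let $\mathsf e,\mathsf h,\mathsf f$ be the standard basis of $\mathfrak{sl}_2$. Give $\mathsf e,\mathsf h,\mathsf f,t$ the degrees $1,0,-1,2$, and let $L^j$ consist of the series with terms of degree at least $j$. Thus
$$L^0=\mathcal O_s\langle\mathsf e,\mathsf h,t\mathsf f\rangle,\qquad L^{-1}=\mathcal O_s\langle t^{-1}\mathsf e,\mathsf h,\mathsf f\rangle.$$
Mark the zero $\ell$ of the field $\mathsf e$ in the fibre over $s$. Then $L^0$ consists of the fields vanishing at $\ell$, and $L^{-1}$ expresses the pole condition of a Hecke connection. The stabilizer of $L^{-1}$ in $L$ is $L^0$. The elementary transformation preserves every $L^j$ and exchanges $t^{-1}\mathsf e$ and $\mathsf f$.

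**Lemma 7.** *There is a $\{p_+,p_-\}$-marked bundle $P$ whose rational vertical fields form $\mathfrak g$, such that $\Gamma$ is holomorphic outside $\{p_+,p_-\}$ and*
$$\Gamma_\mp\subset L^0,\qquad U_\pm\subset L^{-1}\qquad\text{at }p_\pm.$$

*Proof.* At $s=p_+$, choose a lattice $\mathfrak M\supset U_+$ maximal among the $\Gamma_-$-stable lattices on which $tQ$ is integral. Let $\mathfrak M^\sharp$ be its dual for $tQ$. The lattice $\mathfrak M+(t^{-1}\mathfrak M\cap t\mathfrak M^\sharp)$ is again stable and integral, so it equals $\mathfrak M$. Hence $tQ$ diagonalizes on $\mathfrak M$ with entries $1$ or $t$.

The discriminant of $tQ$ has odd valuation, and $Q$ is not integral on $U_+$. So the entries are $1,1,t$, and $\mathfrak M$ is isometric to $L^{-1}$. Since $SO(Q)=PGL_2$, it is conjugate to $L^{-1}$. Its stabilizer contains $\Gamma_-$.

At $s\ne p_\pm$, the form $Q$ is integral on the Lie lattice $\mathcal O_s\Gamma$. Enlarge this to a maximal integral lattice. The same argument gives the entries $1,1,1$ or $1,t,t$. The second type is not maximal, because $x^2+y^2$ is isotropic. So the lattice is conjugate to $\mathfrak{sl}_2(\mathcal O_s)$.

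Boundedness gives $R(\Gamma)\subset\mathcal O_s$ for $s\neq p_\pm$. By (5), $\mathcal O_s\Gamma=\mathfrak{sl}_2(\mathcal O_s)$ for all but finitely many $s$. Regluing $\Sigma\times\mathbb P^1$ by the finitely many conjugations produces $P$. ∎

## 5. Proof of Theorem A and the Corollary

By Lemmas 1 and 7, each Taylor coefficient of $A$ in the minus gauge satisfies the Hecke conditions over $\Sigma\setminus\{p_-\}$. We first show that the Taylor series converges there.

**Convergence.** Let $a,b,c$ be vertical elements of $\mathcal A^n_++\mathcal A^n_-$. Their Wronskian is independent of the gauge. Its Taylor coefficients lie in $k$ and are regular outside $\{p_+,p_-\}$. In the minus gauge, the coefficients of $a,b,c$ lie in $L^{-n}$ at $p_+$. So the coefficients of the Wronskian have poles of order at most $3n$ there. The plus gauge gives the same bound at $p_-$. Hence
$$W(a,b,c)\in\mathcal O\otimes H^0\big(\Sigma,\mathcal O_\Sigma(3np_++3np_-)\big).\tag{9}$$

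Fix $s\ne p_-$ and use the minus gauge. Choose vertical $b_1,b_2,b_3\in\mathcal A_-$ whose values at $m_0$ form a basis of $\mathcal O_s\Gamma_-$. Every vertical $a\in\mathcal A$ is formally $\sum c_jb_j$, with $c_j\in t^{-N}\mathcal O_s[[m]]$ for some $N$. One can take $N=0$ if $a\in\mathcal A_-$.

By Cramer's rule, $c_j$ is a ratio of two functions of the form (9). All Taylor coefficients of the denominator $W(b_1,b_2,b_3)$ are divisible by its value at $m_0$. So the denominator is a power of $t$ times a unit, and $t^Nc_j$ converges near $(m_0,s)$.

Apply this to $a=[X_i^-,b_j]$. Along rays, the $b_j$ then satisfy a linear ODE with holomorphic coefficients, so they converge. Hence every vertical element of $\mathcal A$ converges. By (3), so do the $X_i^-$, and therefore all elements of $\mathcal A$.

**Gluing.** The change from the minus gauge to the plus gauge is obtained by integrating the $X_i^+$ along rays. It is therefore a holomorphic family of automorphisms of $P$ near $\{m_0\}\times(\Sigma\setminus\{p_+,p_-\})$, equal to the identity at $m_0$.

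Cover $\Sigma$ by the complements of small disjoint closed discs about $p_-$ and $p_+$. After shrinking $M$, glue the two constant families by this transition map. We obtain $\mathcal P$ with a Hecke connection, which restricts at $z(\lambda)$ to the given extension.

**The Kodaira–Spencer map.** Let $\Gamma'$ and $\Gamma'_\pm$ be the spaces of algebraic sections of $\mathfrak a$ over $\Sigma\setminus\{p_+,p_-\}$ and $\Sigma\setminus\{p_\pm\}$. Then
$$H^1(\mathfrak a)=\Gamma'/(\Gamma'_++\Gamma'_-).$$
Differentiating the transition map shows that the image of the Kodaira–Spencer map is the image of $\Phi$. By Lemma 2(a), this is the image of $\Gamma$.

The ring $R(\Gamma)$ has fraction field $k$ and contains a function with poles at both $p_\pm$. So the coordinate ring of $\Sigma\setminus\{p_+,p_-\}$ is finite over $R(\Gamma)$, and has a nonzero ideal contained in $R(\Gamma)$. By (5) and Riemann–Roch, $\Gamma$ realizes every element of $L/L^0$ at $p_+$. Thus $\Gamma+\Gamma'_-=\Gamma'$, which proves surjectivity. Finally,
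$$\dim M\ge h^1(\mathfrak a)=3g-1+h^0(\mathfrak a).$$
This proves Theorem A. ∎

**Proof of the Corollary.** Since $\dim M=5$, we have $g\le2$. By surjectivity, the generic member of $\mathcal P$ is a generic marked bundle. An elementary transformation at $\ell_+$ lets us choose its component.

If $g=0$, take the trivial bundle with $p_+=\infty$, $p_-=0$, $\ell_+=\infty$, $\ell_-=0$. The Hecke conditions give the stated form. Equation (1) becomes
$$a_y=a\beta,\quad c_y=-c\beta,\quad\alpha_x=-\alpha b,\quad\gamma_x=\gamma b,\quad\beta_x-b_y=2(c\gamma-a\alpha).$$
So $(ac)_y=(\alpha\gamma)_x=0$. Both products are generically nonzero by Lemma 6, and can be normalized to 1. Then $\varphi_{xy}=\beta_x-b_y=-4\sinh\varphi$.

If $g=1$, take the projectivization of a stable bundle of odd degree. It is rigid, and its adjoint bundle is the sum of the three nontrivial line bundles of order two. Let $\psi_j=\sqrt{\wp-e_j}$ have residue 1 at the origin. Identifying the bracket with the cross product, we get
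$$A_x=\big(S_j\psi_j(z-p_+)\big)_j,\qquad A_y=\big(T_j\psi_j(z-p_-)\big)_j.$$
Nilpotence of the residues means $S\cdot S=T\cdot T=0$. The residues of (1) give the stated equations, with $J=\operatorname{diag}\psi_j(p_+-p_-)$.

If $g=2$, then $h^0(\mathfrak a)=0$ and the Kodaira–Spencer map is bijective. So $M$ is locally the moduli space. The Hecke conditions identify $V_\pm$ with the planes $V_{p_\pm}$ defined in the next section. ∎

## 6. Construction of the transformations

We prove Theorem C, except for the absence of invariants, which is proved in §7.

Let $\mathcal P$ be the universal family near a generic point of $\mathcal H_\Pi$. Consider the meromorphic vector fields on $\mathcal P$ that are tangent to the fibres over $\Sigma$, project to vector fields on $\mathcal H_\Pi$, and have poles only over $\Pi$. Near $p\in\Pi$, trivialize $\mathcal P$ so that $\ell_p$ is constant. The vertical part of such a field then has a *principal part* in $L/L^0$.

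Since $H^0(\mathfrak a)=0$ and the Kodaira–Spencer map is bijective, every collection of principal parts belongs to exactly one such field. Let $\mathcal V_p^n$ consist of the fields with principal part in $L^{-n}/L^0$ at $p$ and zero elsewhere. Let $V_p$ be the projection of $\mathcal V^1_p$.

Inspecting principal parts gives, for $p\ne p'$,
$$[\mathcal V_p^1,\mathcal V_{p'}^1]\subset\mathcal V_p^1+\mathcal V_{p'}^1.\tag{10}$$
The elements $t^{-1}\mathsf e$ and $\mathsf f$ generate the negative-degree part of $L$, so $\mathcal V_p^1$ generates every $\mathcal V_p^n$. Since $\Sigma\setminus\{p\}$ is affine, $L/L^0\to H^1(\mathfrak a)$ is onto. So $V_p$ is bracket generating, and has generic rank two. Let $T_p$ be the bracket of a local basis of $V_p$.

**Lemma 8.** *For $p\ne p'$, the distribution $D=V_p+V_{p'}$ has generic rank four and contains neither $T_p$ nor $T_{p'}$. If $d\ge6$, then $T_p$ and $T_{p'}$ are generically independent modulo $D$.*

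*Proof.* If $V_p\cap V_{p'}\ne0$ generically, (10) makes $D$ integrable. If $T_p\in D$, then $[V_p,D]\subset D$. Finally, suppose $D'=D+\langle T_p\rangle$ equals $D+\langle T_{p'}\rangle$. The Jacobi identity gives $[V_p,T_{p'}]\subset D'$, so $[V_p,D']\subset D'$. Each case contradicts bracket generation by $V_p$. ∎

Thus $V_\pm=V_{p_\pm}$ defines a hyperbolic system, and $\mathcal V^1_{p_\pm}$ defines a Hecke connection. Its holonomy algebras are
$$\Gamma_\pm=H^0(\Sigma\setminus\{p_\pm\},\mathfrak a).\tag{11}$$
Their Wronskians include nonconstant functions of $z$ alone. Wronskians vanish for an affine family, and are functions of $\tilde w$ alone for a family independent of the parameter. So this family is essential.

If $d=5$, Lemma 8 shows that the Levi form of $V$ is nondegenerate on $V_+$ and on $V_-$. These planes are orthogonal by (10). So $V$ is contact and the system is Monge–Ampère.

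On the six-manifold $\mathcal H_{\Pi\cup\{z\}}$, both $\pi_i$ take $V_\pm$ isomorphically to $V_\pm$, since they preserve the conditions at $p_\pm$. Their kernels are the two lines in $V_z$ given by the principal parts $\mathsf f$ and $t^{-1}\mathsf e$. The pulled-back contact forms $\theta_1,\theta_2$ thus have different Cauchy characteristics. So they are generically independent, and their common kernel is $V$.

By Lemma 8, $V+[V,V]$ is the whole tangent bundle. Hence $d\theta_1$ and $d\theta_2$ are independent on $V$, and span the 2-forms vanishing on $V_+\times V_-$. This is the definition of a Bäcklund transformation in [C].

Clelland's torsion vectors $(B_1,B_2)$ and $(C_1,C_2)$ are, up to scale, the components of $T_z$ and $T_{p_-}$ modulo $V_z+V_-$. They are independent by Lemma 8, and likewise for the other pair. This is genericity in the sense of [H1].

**Example.** For $g=0$, take $\Pi=\{t_1,\dots,t_8\}$ and marks $u_1,\dots,u_8$ in the trivial bundle. On $(\mathbb P^1)^8/PGL_2$,
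$$V_{t_i}=\Big\langle\ \partial_{u_i},\ \ \sum_{j\ne i}\frac{(u_j-u_i)^2}{t_j-t_i}\,\partial_{u_j}\Big\rangle .$$
Any two of these planes define a Monge–Ampère equation. The same formula with nine points gives its Bäcklund transformation, with parameter $t_9$.

## 7. Conservation laws

We prove Theorem B. Work in the minus gauge at $p_+$, and now let $L$ denote formal Laurent series. Then $A(V_+)\subset L^{-1}$ and $A(V_-)\subset L^0$.

Let $c$ be the codimension of the closure of $\Gamma_-$ in $L^0$. It is finite by (5), since the ring $R'$ of Lemma 6 has finite codimension in its normalization.

Put $\Lambda=t^{-1}\mathsf e+\mathsf f$ and $Z=\mathbb C((t))\Lambda$. Then $L=Z\oplus Z^\perp$. The space $Z^\perp$ has dimension one in each degree, and $\operatorname{ad}\Lambda$ is a bijection of $Z^\perp$ of degree $-1$. The subalgebra
$$\mathfrak s_n=(Z\cap L^0)+L^n$$
has codimension $n$ in $L^0$.

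By Lemma 6, for generic $v\in V_+$ at $m_0$ both degree $-1$ coefficients of $A_v$ are nonzero. Fix a $V_+$-curve tangent to such a vector, and work near its jets $\mu\in M^n_+$.

**Lemma 9.** *There are successive gauge transformations on $M^n_+$, with values in $\exp L^0$, after which*
$$A(V_+)\subset Z+L^{n-1},\qquad A(V_-)\subset\mathfrak s_n .$$

*Proof.* Let $D$ be a section of $V_+$ with nonzero projection to $M$. On $M^1_+$, a diagonal gauge transformation gives $A_D\equiv\sigma\Lambda\bmod L^0$, with $\sigma\ne0$.

Assume the first inclusion on $M^n_+$ and pull back to $M^{n+1}_+$. Let $r$ be the $Z^\perp$-component of $A_D$ in degree $n-1$. Choose $y\in Z^\perp$ of degree $n$ with $r+\sigma[\Lambda,y]=0$. The gauge transformation $e^y$ changes $A$ by $[A,y]$ modulo $L^n$, so it removes $r$. On the new fibre direction, $A$ takes values in $L^n$. This proves the first inclusion.

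For the second, suppose $A(V_-)\subset\mathfrak s_j$ with $j<n$; this holds for $j=0$. For $v\in V_-$, equation (1) reads
$$[A_D,A_v]=v(A_D)-D(A_v)+A_{[D,v]}\in Z+L^j.$$
Its $Z^\perp$-component in degree $j-1$ shows that the $Z^\perp$-component of $A_v$ in degree $j$ vanishes. So $A(V_-)\subset\mathfrak s_{j+1}$. ∎

For $j\ge1$ and $n>2j$, let $\omega_j$ be the coefficient of $t^j\Lambda$ in $A$. Later gauge steps do not change it. For $v_\pm\in V_\pm$, the $Z$-component of $[A_{v_+},A_{v_-}]$ lies in $L^{2n-1}$. By (1), $\omega_j$ is therefore a conservation law.

Suppose $r$ independent combinations of the $\omega_j$ are trivial, with potentials $F_1,\dots,F_r$. The $\omega_j$ vanish on the fibres of a prolongation step of sign minus. So the $F_i$ descend, step by step, to some $M_+^n$. Take $n$ large.

The same combinations of coefficients define independent characters $\chi_1,\dots,\chi_r$ of $\mathfrak s_n$, with $\chi_i(A_v)=v(F_i)$ for $v\in V_-$. The fields $X+a$ with $a\in\mathfrak s_n$ and $\chi_i(a)=X(F_i)$ are closed under brackets. So a conjugate of $\Gamma_-(\mu)$ lies in $\mathfrak s_n\cap\bigcap_i\ker\chi_i$. This is a closed subspace of codimension $n+r$ in $L^0$. Lemma 4 gives
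$$n+r\le c+\nu(\mu)\le c+n.\tag{12}$$
Thus the infinitely many $\omega_j$ satisfy at most $c$ independent relations. This proves Theorem B. ∎

The same argument applies to $\mathcal H_\Pi$, where (11) gives $c=0$. Then (12) forces $\nu(\mu)=n$, so $V_-$ is bracket generating on each $M^n_+$ at generic points. With its mirror image, this shows that $\mathcal H_\Pi$ has no Darboux invariants, and completes the proof of Theorem C. ∎

## 8. Proof of Theorem D

**(a)** Pull both families back to $N$. By Lemma 4, their holonomy algebras $\Gamma_{i,\pm}$ have finite codimension in those on $M_i$. They therefore span the same $\mathfrak g_i=\mathfrak{sl}_2(k_i)$ and are unbounded at the same points.

Their Wronskians also generate the same fields. Indeed, choose $a_1,a_2,a_3$ in the smaller algebra with Wronskian $\delta\neq0$. The elements $r$ of the original Wronskian ring for which $ra_1$ lies in the smaller algebra form a subspace of finite codimension. Each such $r\delta$ is a Wronskian, and every element of the original ring is a ratio of two of them. Hence §§4–5 apply to each family on $N$, with the same marked curve.

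Now treat the pair as one extension with two fibre coordinates. Lemmas 1 and 2 hold with the same proofs. They give
$$\Gamma_-\subset U_+\subset\Gamma\subset\mathfrak g_1\oplus\mathfrak g_2,$$
projecting onto the corresponding spaces for each family. Put $I_i=\Gamma_-\cap\mathfrak g_i$.

Suppose $I_1\ne0$. It is an ideal of $\Gamma_{1,-}$, so it is a module over $R(\Gamma_{1,-})$ and spans $\mathfrak g_1$. Let $\tau$ be a nonconstant element of this ring. Then $\Gamma_{1,-}\subset H^0(\Sigma_1\setminus\{p_-\},\operatorname{ad}P_1)$ is a finite $\mathbb C[\tau]$-module, and $I_1$ has the same rank. So $I_1$ has finite codimension. Since $\Gamma_{1,-}/I_1\cong\Gamma_{2,-}/I_2$, so does $I_2$.

Choose $u=(u_1,u_2)\in U_+$ such that both $Q(u_i)$ have a pole at $p_+$. Repeat the count of Lemma 6, using two elements of $I_1$ and two of $I_2$. It gives $4j-C\le2j+3$ for all $j$, which is impossible. By symmetry, $I_1=I_2=0$.

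By Lemma 2(c), any $x\in\Gamma\cap\mathfrak g_i$ now commutes with a subspace of finite codimension in $\Gamma_-$. So $x=0$. Thus $\Gamma$ is the graph of an isomorphism $\phi:\Gamma_1\to\Gamma_2$, which takes $\Gamma_{1,\pm}$ to $\Gamma_{2,\pm}$.

By (4), $\phi$ induces an isomorphism of the Wronskian rings, and hence of the curves. It matches the points $p_\pm$, where $\Gamma_{i,\pm}$ is unbounded. After this identification, $\phi$ is given by an element of $PGL_2(k)$.

By Lemma 1, $A_2=\phi(A_1)$ in the minus gauge. The resulting gauge transformation is meromorphic away from $p_-$. It intertwines all lifts, so it also equals $\phi$ in the plus gauge. It is therefore meromorphic at $p_-$ as well.

**(b)** Apply (a) to an isomorphism between two such systems. By (11), the lattices $\mathcal O_s\Gamma_\pm$ recover the sheaf $\mathfrak a$. The set $\Pi$ consists of the points where $\mathfrak a$ is not conjugate to $\mathfrak{sl}_2(\mathcal O_s)$. This proves the first claim. For the second, necessity is (a), and for sufficiency take $N=\mathcal H_{\Pi\cup\Pi'}$.

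**(c)** By the Corollary, the genus-two leg identifies the transformation locally with $\mathcal H_{\{p_+,p_-,z_1\}}$, and that leg with the forgetful map. In particular, $V_\pm$ are bracket generating on it. By (a), the other leg also has genus two. It gives a second such identification, with a point $z_2$.

By the proof of (b), the curves can be identified so that $z_1=z_2=z$ and the sheaves $\mathfrak a$ agree. The lattice $L^0$ lies in exactly two conjugates of $\mathfrak{sl}_2(\mathcal O_s)$, and the elementary transformation exchanges them. So the two marked bundles differ by elementary transformations over a subset of $\{p_+,p_-,z\}$.

Those over $p_\pm$ are isomorphisms of the Monge–Ampère system. The one over $z$ must occur, because the two legs have different fibres. Hence the transformation is the Hecke correspondence. ∎

## References

[AF] I. M. Anderson, M. E. Fels, *Bäcklund transformations for Darboux integrable differential systems: examples and applications*, arXiv:1407.3011.

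[BGH] R. Bryant, P. Griffiths, L. Hsu, *Hyperbolic exterior differential systems and their conservation laws, I*, Selecta Math. 1 (1995).

[BM] H. Baran, M. Marvan, *Classification of integrable Weingarten surfaces possessing an sl(2)-valued zero curvature representation*, arXiv:1002.0992.

[BMZ] M. Burger, S. Mozes, R. Zimmer, *Linear representations and arithmeticity of lattices in products of trees*, in Essays in Geometric Group Theory, 2009.

[C] J. N. Clelland, *Homogeneous Bäcklund transformations of hyperbolic Monge–Ampère systems*, arXiv:math/0111208.

[Ch] I. V. Cherednik, *Relativistically invariant quasiclassical limits of integrable two-dimensional quantum models*, Theor. Math. Phys. 47 (1981).

[CI1] J. N. Clelland, T. A. Ivey, *Parametric Bäcklund transformations I: phenomenology*, arXiv:math/0208035.

[CI2] J. N. Clelland, T. A. Ivey, *Bäcklund transformations and Darboux integrability for nonlinear wave equations*, Asian J. Math. 13 (2009), 15–64.

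[CI3] J. N. Clelland, T. A. Ivey, *Geometric characterization and classification of Bäcklund transformations of sine-Gordon type*, arXiv:1311.4016.

[DS] V. G. Drinfeld, V. V. Sokolov, *Lie algebras and equations of Korteweg–de Vries type*, J. Soviet Math. 30 (1985).

[H1] Y. Hu, *Geometry of Bäcklund transformations I: generality*, arXiv:1902.04658.

[H2] Y. Hu, *Geometry of Bäcklund transformations II: Monge–Ampère invariants*, arXiv:1904.02827.

[IM] S. Igonin, G. Manno, *On Lie algebras responsible for zero-curvature representations and Bäcklund transformations of (1+1)-dimensional scalar evolution PDEs*, arXiv:1804.04652.

[K] I. Krichever, *Vector bundles and Lax equations on algebraic curves*, arXiv:hep-th/0108110.

[LOZ] A. Levin, M. Olshanetsky, A. Zotov, *Hitchin systems – symplectic Hecke correspondence and two-dimensional version*, arXiv:nlin/0110045.

[R] Yu. P. Razmyslov, *Simple Lie algebras satisfying the standard Lie identity of degree 5*, Math. USSR-Izv. 26 (1986), 553–590.

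[W] G. Willis, *The structure of totally disconnected, locally compact groups*, Math. Ann. 300 (1994).

[WE] H. D. Wahlquist, F. B. Estabrook, *Prolongation structures of nonlinear evolution equations*, J. Math. Phys. 16 (1975).
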